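# The Poisson law for Hecke and Laplace eigenvalues beyond the transition range

Claude

*Autonomous unpublished manuscript*

**Abstract.** Arithmetic quantum chaos predicts that Hecke eigenvalues, and the Laplace eigenvalues of congruence surfaces, fluctuate like independent random points. We prove this, unconditionally and with the exact constant, for a range of frequencies beyond the transition range of the trace formula. For a fixed prime $p$, the power sums of the Satake parameters at $p$ of the weight $k$ eigenforms are asymptotically Gaussian with the Poisson variance. Consequently their discrepancy is at least $k^{-1/2-\epsilon}$ for almost all $k$. For almost all primes $q$, the number variance of the Maass spectrum of $\Gamma_1(q)$, separated by nebentypus, is asymptotic to the Poisson variance in a range of windows at the logarithmic scale.

## 1. Introduction

In this paper we study the fluctuations in Weyl's law for Hecke and Laplace eigenvalues. We first recall the prediction and what is known about it, and then state our results.

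Fix a prime $p$. Let $B_k$ be the Hecke basis of the cusp forms of even weight $k$ and level one, and put $d_k=|B_k|=k/12+O(1)$. Write the normalized eigenvalues as $\lambda_f(p)=2\cos\theta_f$, and let $\mu_k$ be their empirical measure. Serre [Se] showed that $\mu_k$ tends to the Plancherel measure $\mu_p$.

### 1.1 The error term and the Poisson prediction

The discrepancy $D(\mu_k,\mu_p)$ is $O(1/\log k)$ by [MS]. Improving on Gamburd, Jakobson and Sarnak [GJS], Jung and Sardari [JS] found a sparse sequence of weights on which it is $\gg k^{-1/3}(\log k)^{-2}$. For typical weights they expect the size $k^{-1/2+o(1)}$, because the $\theta_f$ should behave like independent samples from $\mu_p$.

This model is tested by the power sums
$$P_k(m)=\sum_{f\in B_k}2\cos m\theta_f .$$
For independent samples and large $m$, they would have mean $O(d_kp^{-m/2})$ and be asymptotically Gaussian with variance $2d_k$. When $p^{m/2}$ is much smaller than $k$, the variance over $k$ is a diagonal sum and is smaller than this [GJS, JS]. The model can hold only beyond the transition range $k\approx4\pi p^{m/2}$, where the off-diagonal terms of the trace formula matter.

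The Laplacian on an arithmetic surface behaves in the same way. Bogomolny, Leyvraz and Schmit [BLS] derived its Poisson form factor heuristically from correlations of class numbers, and Peter [Pe] evaluated these correlations for fixed shifts. Luo and Sarnak [LuS] proved lower bounds for the number variance. Rudnick [Ru] proved a central limit theorem below the transition, where the variance is not Poisson.

Beyond the transition, Sarnak [Sa] and Li and Sarnak [LiS] reduced the variance to the mean square of Kloosterman sums over the moduli. Sharpening [FM], Xi [Xi] and Jiang and Lau [JL] recently estimated such moments, and [JL] applies this to the modular surface. These results concern orders of magnitude. As far as we know, the Poisson asymptotic has not been proved before for Hecke eigenvalues at a fixed prime, or for Laplace eigenvalues of arithmetic hyperbolic surfaces.

### 1.2 Main results

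Fix a smooth $\Phi\ge0$ supported in $[1,2]$ with $\int u\Phi(u)\,du=1$. We write $\hat\phi(y)=\int\phi(x)e^{-ixy}dx$.

#### 1.2.1 Hecke eigenvalues

Choose an even weight $k$ at random with probability proportional to $\Phi((k-1)/K)$, and denote expectation by $\langle\cdot\rangle_K$. The form factor is
$$\mathcal F(m,K)=\frac{\langle P_k(m)^2\rangle_K}{\langle 2d_k\rangle_K},$$
and its Poisson value is $1$. Let $\Delta(m,K)$ be the supremum distance between the distribution function of $P_k(m)/\sqrt{2d_k}$ and the standard normal one.

**Theorem 1.1.** *Let $p$ be a fixed prime.*

(i) *For large $K$ and $K\le p^{m/2}\le K^{31/30}$, we have $\mathcal F(m,K)\ll1$.*

(ii) *If $\kappa\to\infty$ and $M\ge\kappa^3$, then*
$$\frac1M\sum_{M<m\le2M}\bigl|\mathcal F(m,p^{m/2}/\kappa)-1\bigr|\to0 .$$

(iii) *We have*
$$\lim_{\kappa\to\infty}\ \limsup_{M\to\infty}\ \frac1M\sum_{M<m\le2M}\Delta(m,p^{m/2}/\kappa)=0 .$$

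**Corollary 1.2.** *If $\varepsilon(k)\to0$, then $D(\mu_k,\mu_p)\ge\varepsilon(k)\,k^{-1/2}/\log k$ for a set of even weights of relative logarithmic density one.*

So the exponent $1/2$ expected in [JS] cannot be improved for typical weights.

#### 1.2.2 Laplace eigenvalues

Let $q$ be prime. The spectrum of $\Gamma_1(q)$ splits according to the even characters $\chi$ modulo $q$. Let $\frac14+r_j^2$, with $r_j\ge0$, be the cuspidal eigenvalues with nebentypus $\chi$. Their density near $r$ is about $(q+1)r/6$. For a real even function $\phi$ and $L=\log(qT)$, put $N_\chi(r)=\sum_j\phi(L(r_j-r))$ and
$$\Sigma^2(q,T)=\frac2{q-1}\sum_{\chi\text{ even}}\int\Phi\Big(\frac rT\Big)\Big|N_\chi(r)-\frac{(q+1)r\hat\phi(0)}{6L}\Big|^2\frac{dr}T .$$
A Poisson process would give $\Sigma^2\sim\frac{qT}{12\pi L}\int\hat\phi^2$, while random matrices would give a bounded variance.

**Theorem 1.3.** *Fix $0<\eta\le1/40$, and let $\hat\phi$ be smooth and supported in $|u|\le2+\eta/2$. Put $Q=T^\eta$. As $T\to\infty$, all but $o(Q/\log Q)$ primes $q\in(Q,2Q]$ satisfy*
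$$\Sigma^2(q,T)=\frac{qT}{12\pi L}\Big(\int_{|u|>2}\hat\phi(u)^2\,du+o(1)\Big).$$

Thus the frequencies $|u|<2$ contribute nothing at this order, and the frequencies $|u|>2$ contribute exactly their Poisson share.

**Remark.** These theorems concern the scale $1/\log k$ or $1/\log T$. They do not improve the upper bound $O(1/\log k)$, and they say nothing about individual spacings. The asymptotic for the modular surface itself remains open.

Both proofs reduce the variance to sums $\sum_cS(a,1;c)^2/c$ (Section 2). For fixed $a$, the large prime factors of $c$ prevent an asymptotic evaluation. Our main observation is that $a$ moves in both problems, through the powers of $p$ or through $\bar q^{\,2}$. This removes the large prime factors, while the small ones are averaged by the rest of the modulus (Section 3). For powers of $p$, the Erdős–Murty bound on multiplicative orders is just strong enough. Kurlberg and Rudnick used it in a similar spirit for cat maps [KR].

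Throughout, $\ell$ is a prime, $\tau$ is the divisor function and $\sigma$ is the sum of divisors. Implied constants may depend on $p,\Phi,\phi,\eta,\epsilon$.

## 2. Sums of class numbers

### 2.1 Preliminary

We use Weil's bound $|S(u,v;c)|\le\tau(c)(u,v,c)^{1/2}c^{1/2}$, and for coprime $c_0,c_1$ the relation
$$S(u,v;c_0c_1)=S(u\bar c_1^2,v;c_0)\,S(u\bar c_0^2,v;c_1).\tag{2.1}$$

For a nonsquare discriminant $D$, let $\rho_r(D)=\#\{x\bmod 2r:x^2\equiv D\bmod 4r\}$ and
$$\mathcal L(s,D)=\frac{\zeta(2s)}{\zeta(s)}\sum_{r\ge1}\frac{\rho_r(D)}{r^s}.$$
This is a quadratic Dirichlet $L$-function times a finite factor which is $O(|D|^\epsilon)$ for $\Re s\ge\frac12$ [Za, SY]. Hence $\mathcal L(1,D)\ll|D|^\epsilon$. The Weyl bound [PY] gives $\mathcal L(\frac12+iy,D)\ll(|D|(1+|y|))^{1/6+\epsilon}$.

Let $n$ be $1$ or a power of $p$, and put $a_n(t)=\mathcal L(1,t^2-4n)$. The number $\rho_r(t^2-4n)$ counts the solutions of $x+y\equiv t$, $xy\equiv n \pmod r$. Detect the second congruence by characters $e(z(xy-n)/r)$, sum over $x$, and sort by $d=(z,r)$. This gives
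$$\sum_{xy\equiv n\,(r)}e\Big(\frac{l(x+y)}r\Big)=\sum_{d\mid(l,r)}d\,S(l^2/d^2,n;r/d).$$
Fourier inversion then gives an expansion of the kind used by Bykovskii and in [SY]:
$$\frac{\mathcal L(s,t^2-4n)}{\zeta(2s)}=\sum_{r\ge1}\frac1{r^{1+s}}\sum_{l\bmod r}S(l^2,n;r)\,e(lt/r)\qquad(\Re s\text{ large}).\tag{2.2}$$
For $(b,c)=1$ we accordingly define
$$\beta_n(b/c)=\zeta(2)\sum_{d\ge1}\frac{S(b^2d^2,n;cd)}{(cd)^2}.$$

### 2.2 Almost periodicity

Let $A$ be a real sequence on an interval $I\subset[-Y,Y]$. Let $B$ be a function on $\mathbb Q/\mathbb Z$ with $B(-\xi)=\overline{B(\xi)}$ and $\sum|B|^2\ll1$. We call $A$ *almost periodic with coefficients $B$* if $A\ll Y^\epsilon$ and there is a polynomial $A^\flat(t)=\sum B^\flat(\xi)e(\xi t)$, with denominators $\ll Y^{1/5}$, such that
$$\sum_{t\in I}|A-A^\flat|^2\ll Y^{5/6+\epsilon},\qquad\sum_\xi|B-B^\flat|^2\ll Y^{-1/6+\epsilon}.$$

**Lemma 2.1.** *Suppose that $\sqrt n\le Y$ and that $t^2-4n$ is never a square on $I$. Then $a_n$ is almost periodic with coefficients $\beta_n$, and the denominators of $a_n^\flat$ are at most $Y^{1/6}$. Also $\beta_n(b/c)\ll c^{-3/2+\epsilon}$.*

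*Proof.* Take (2.2) at $s=1$, with a smooth cutoff equal to $1$ for $r\le Z=Y^{5/6}$ and to $0$ for $r\ge2Z$. Moving the Mellin contour to $\Re s=\frac12$ shows that this sum equals $a_n(t)/\zeta(2)+O(Y^{1/3+\epsilon}Z^{-1/2})$. Let $a_n^\flat/\zeta(2)$ be its part with $r\le Y^{1/6}$.

Let $d_p$ be the $p$-part of $d$. Then $(b^2d^2,n,cd)^{1/2}\le d_p$ and $\sum_{d\le x}d_p\ll x\log 2x$. So a dyadic block $r\asymp R$ has coefficient $O(R^{-1/2+\epsilon}/c)$ at $b/c$, and the squares of its coefficients sum to $O(R^{-1+\epsilon})$. By the large sieve, the squares of its values on $I$ sum to $O((Y+R^2)R^{-1+\epsilon})$. Summing over the blocks proves every assertion. ∎

Put $w(c)=\prod_{\ell\mid c}(1-\ell^{-2})^{-2}$.

**Lemma 2.2.** *If $(c,n)=1$, then*
$$\beta_n(b/c)=\frac{\sigma(n)}n\,\frac{S(b^2n,1;c)}{c^2}\,w(c)^{1/2}.$$
*If $n=p^m>1$ and $p\mid c$, then $\beta_n(b/c)\ll1/n$.*

*Proof.* In the first case, a term with $\ell\mid(c,d)$ vanishes, since $\ell^2$ divides the modulus and $\ell$ divides exactly one argument. For $(c,d)=1$, the Kloosterman sum is $S(b^2n,1;c)S(0,n;d)$ by (2.1). Now use $\sum_dS(0,n;d)d^{-2}=\sigma(n)/(n\zeta(2))$.

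In the second case let $p^j\|c$, and group the terms by $p^i\|d$. By (2.1), the factor prime to $p$ does not depend on $i$. For $i+j\le m$ the factor at $p$ is the Ramanujan sum $S(p^{2i},0;p^{i+j})$, and
$$\sum_{i\ge0}p^{-2(i+j)}S(p^{2i},0;p^{i+j})=-p^{-2j}+\sum_{i\ge j}\Big(1-\frac1p\Big)p^{-i-j}=0 .$$
The terms with $i+j>m$ contribute $O(p^{-m})$ to either series. ∎

### 2.3 The variance formula

We consider two settings.

- (H) $Y=2\sqrt n$, $I=\{|t|<Y\}$ and $\omega_t=\arccos(t/Y)$.
- (L) $n=1$, $I=[3,Y]$ and $\omega_t=\operatorname{arccosh}(t/2)$.

In both, $|\omega'_t|=|t^2-4n|^{-1/2}$. Define
$$\mathcal V(H)=H^2\sum_{\xi\in\mathbb Q}|B(\xi)|^2\Phi(H\xi),$$
and note that
$$\mathcal V(H)\ll(H+H^2)\sum_{\xi\in\mathbb Q/\mathbb Z}|B(\xi)|^2.\tag{2.3}$$

**Proposition 2.3.** *Let $K\le Y\le K^{26/25}$. Let $A$ be almost periodic with coefficients $B$, and let $V$ be real with $V,V'\ll1$. Put $H_t=2\pi|t^2-4n|^{1/2}/K$. Then*
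$$\sum_{t,t'\in I}A(t)A(t')V(\omega_t)V(\omega_{t'})\hat\Phi(K(\omega_t-\omega_{t'}))=\frac K{2\pi}\int V(\omega_t)^2\,\mathcal V(H_t)\,|d\omega_t|+O(K^{199/200}).$$

*Proof.* Put $\gamma(h)=\sum|B(\xi)|^2e(h\xi)$, an even function of $h$. For any interval $I'$ such that $I'$ and $I'+h$ lie in $I$,
$$\sum_{t\in I'}A(t)A(t+h)=\gamma(h)|I'|+O(Y^{11/12+\epsilon}).\tag{2.4}$$
Indeed, replacing $A$ by $A^\flat$, or $B^\flat$ by $B$, costs this much by Cauchy–Schwarz. There are $O(Y^{2/5})$ frequencies, spaced $\gg Y^{-2/5}$ apart, so distinct frequencies contribute $O(Y^{4/5})$.

Since $|\omega'|\gg1/Y$, only the differences $h=t'-t$ with $|h|\le H_0=Y^{1+\epsilon}/K$ matter. There are $O(Y^{3/4})$ values of $t$ with $|t^2-4n|\le Y^{3/2}$ or within $H_0$ of an endpoint. They contribute $O(Y^{3/4+\epsilon}H_0)$ to the sum, and by (2.3) also to the integral.

For the other $t$ we have $\omega'\ll Y^{-3/4}$ and $\omega''\ll Y^{-5/4}$. We may therefore replace the weight by $V(\omega_t)^2\hat\Phi(\pm2\pi h/H_t)$, at a total cost of $O(Y^{3/4+\epsilon}H_0^3)$. This weight has variation $O(\log Y)$ in $t$. By (2.4) and partial summation, the sum is
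$$\int V(\omega_t)^2\sum_h\gamma(h)\hat\Phi(2\pi h/H_t)\,dt+O(Y^{11/12+\epsilon}H_0).$$
By Poisson summation the inner sum is $\mathcal V(H_t)/H_t$. Finally $dt/H_t=K|d\omega_t|/2\pi$, and $Y^{23/12}/K\le K^{149/150}$. ∎

## 3. The mean square of Kloosterman sums

For a nonzero rational $a$, put $F(a;c)=S(a,1;c)^2/c$ if $a$ is a unit modulo $c$, and $F(a;c)=0$ otherwise. Thus $0\le F(a;c)\le\tau(c)^2$. Define
$$\mathcal M(a;X)=\sum_cF(a;c)w(c)\Psi(c),\qquad\Psi(c)=X^2c^{-3}\Phi(X/c).$$
The weight $\Psi$ is supported in $[X/2,X]$, is $O(1/X)$, and has integral $1$. For an integer $b$ put
$$\mathfrak S(b)=\prod_{\ell\mid b}\Big(1-\frac1\ell\Big)\prod_{\ell\nmid b}\Big(1+\frac1{\ell(\ell^2-1)}\Big).$$
Comparing Euler factors gives
$$\sum_b\frac{\mathfrak S(b)}{b^2}=\zeta(2),\qquad\sum_b\frac{\mathfrak S(bp)}{b^2}=\Big(1-\frac1p\Big)\zeta(2).\tag{3.1}$$

**Proposition 3.1.** *Fix $b\ge1$ and let $X\to\infty$.*

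(i) *The mean of $|\mathcal M(b^2p^m;X)-\mathfrak S(bp)|$ over $M<m\le2M$ tends to $0$, uniformly for $M\ge X^{5/2}$.*

(ii) *The mean of $|\mathcal M(b^2/q^2;X)-\mathfrak S(b)|$ over the primes $Q<q\le2Q$ tends to $0$, uniformly for $Q\ge X^3$.*

### 3.1 Preliminary

Let $g_a(c)$ be the mean of $F(ax^2;c)$ over the units $x$ modulo $c$. It is multiplicative in $c$.

**Lemma 3.2.** *If $a$ is a unit at $\ell$, then $g_a(\ell)=1+O(1/\ell)$ and $\sum_{e\ge1}g_a(\ell^e)\ell^{-e}=(\ell+1)/\ell^2$.*

*Proof.* For a unit $x$ we have $S(ax^2,1;\ell^e)=\sum_ye(x(y+a\bar y)/\ell^e)$. Let $\nu_e$ be the probability that $\ell^e$ divides $(y-y')(yy'-a)$, for independent Haar-random $y,y'\in\mathbb Z_\ell^\times$. Summing the square over all $x$ and subtracting the nonunits gives
$$g_a(\ell^e)=\varphi(\ell^e)(\nu_e-\nu_{e-1}/\ell).$$
Here $\nu_0=1$ and $\nu_1=2/\ell+O(\ell^{-2})$. The sum $\sum_{e\ge1}\nu_e$ is the expected valuation of the product, which is $2\sum_{e\ge1}1/\varphi(\ell^e)=2\ell/(\ell-1)^2$. Both claims follow. ∎

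**Lemma 3.3.** *The mean of $F(x;\ell)$ over a coset of a subgroup $\mathcal G\subset\mathbb F_\ell^\times$ is $1+O(\sqrt\ell/|\mathcal G|)$.*

*Proof.* We have $\sum_{x\ne0}S(x,1;\ell)^2=\ell^2-\ell-1$. For nontrivial $\chi$ with Gauss sum $\mathfrak g(\chi)$, opening the square gives
$$\sum_x\chi(x)S(x,1;\ell)^2=\mathfrak g(\chi)^2\sum_{u\ne0,1}\chi(-u)\bar\chi(1-u)^2,$$
which has modulus at most $\ell^{3/2}$. Expand the indicator of the coset in characters. ∎

### 3.2 A uniform upper bound

Bounds of the next kind appear in [Xi, JL]. We need uniformity in $a$ and a tail estimate, so we give a proof by the method of Erdős and Shiu [Sh].

**Lemma 3.4.** *Uniformly in $a$, we have $\sum_{c\le X}F(a;c)\ll X$, and hence $\mathcal M(a;X)\ll1$. For an integer $U\ge8$, the $c$ whose $X^{1/U}$-smooth part exceeds $X^{1/4}$ contribute $O(e^{-U}X+X^{19/20})$.*

*Proof.* Let $y=X^{1/u}\ge e^{96}$. Rankin's trick with exponent $24/\log y$, together with Lemma 3.2, gives
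$$\sum_{\substack{c_0>X^{1/8}\\ c_0\ y\text{-smooth}}}\frac{g_a(c_0)}{c_0}\ll e^{-3u}\log y.\tag{3.2}$$

We may assume $c>X^{1/4}$. Order the prime powers of $c$ by their primes, and let $c_0$ be the longest initial product not exceeding $X^{1/4}$. Write $c=c_0c_1$, and let $\ell$ be the least prime factor of $c_1$.

If $\ell\le X^{1/8}$ and $c_0\le X^{1/8}$, then $c$ has a squarefull divisor larger than $X^{1/8}$. If $\ell\le e^{96}$ and $c_0>X^{1/8}$, then $c$ has a large divisor composed of bounded primes. These two cases cover $O(X^{15/16})$ integers, which contribute $O(X^{19/20})$.

Otherwise define the integer $u$ by $X^{1/(u+1)}<\ell\le X^{1/u}$. By (2.1), $F(a;c)\le4^uF(a\bar c_1^2;c_0)$. By the upper bound sieve, each reduced class modulo $c_0$ contains $O\big(uX/(c_0\varphi(c_0)\log X)\big)$ possible values of $c_1$. So this $u$ contributes
$$\ll\frac{u4^uX}{\log X}\sum_{c_0}\frac{g_a(c_0)}{c_0}.$$
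For $u<8$ this is $O(X)$. For $u\ge8$ we have $c_0>X^{1/8}$, and (3.2) gives $O(4^ue^{-3u}X)$. Now sum over $u$. In the last assertion of the lemma only $u\ge U$ occurs. ∎

### 3.3 Proof of Proposition 3.1

Let $a$ be $b^2p^m$ or $b^2/q^2$, and let $\mathfrak S$ be the claimed limit. Fix a large integer $U$ and put $z=X^{1/U}$. Write $c=c_0c_1$, where $c_0$ is now the $z$-smooth part of $c$.

Let $\mathcal C$ be the set of $c\in[X/2,X]$ coprime to $a$ with $c_0\le X^{1/4}$. It does not depend on $m$ or $q$. By Lemma 3.4, restricting $\mathcal M$ to $\mathcal C$ costs $O(e^{-U})+o(1)$. Write $F(c)=F(a;c)$ and $G(c)=F(a\bar c_1^2;c_0)$.

*Step 1: the small primes.* Fix $c_0$ and a reduced class $x$ modulo $c_0$. The fundamental lemma of the sieve, with level $X^{1/4}$ [IK, Chapter 6], gives
$$\sum_{c_1\equiv x\,(c_0)}\Psi(c_0c_1)=\frac{1+O(e^{-U/4})+o(1)}{c_0\varphi(c_0)}\prod_{\ell\le z}\Big(1-\frac1\ell\Big).$$
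Also $w(c_1)=1+o(1)$. Summing $F(a\bar x^2;c_0)$ over $x$ produces $\varphi(c_0)g_a(c_0)$. We complete the sum over $c_0$ by (3.2). By Lemma 3.2, the Euler factor at $\ell\nmid a$ is
$$\Big(1-\frac1\ell\Big)\Big(1+(1-\ell^{-2})^{-2}\,\frac{\ell+1}{\ell^2}\Big)=1+\frac1{\ell(\ell^2-1)}.$$
Hence, for every $m$ or $q$,
$$\sum_{c\in\mathcal C}G(c)w(c)\Psi(c)=\mathfrak S+O(e^{-U/4})+o(1).\tag{3.3}$$
It remains to show that $\sum_{c\in\mathcal C}(F-G)w\Psi$ is $o(1)$ on average. We then let $U\to\infty$.

*Step 2: primes of small order, in case (i).* Let $o_\ell$ be the order of $p$ modulo $\ell$. Erdős and Murty [EM] proved that for any function $\epsilon(\ell)\to0$, we have $o_\ell\ge\ell^{1/2+\epsilon(\ell)}$ outside a set of primes of density zero. So the set $\mathcal E$ of primes with $o_\ell<\sqrt\ell\exp((\log\ell)^{2/3})$ has density zero.

We have $F\le4^UG$. For fixed $c_1$, Lemma 3.4 applied to $a/c_1^2$ gives $\sum_{c_0}G(c)\ll X/c_1$. The sum of $1/c_1$ over those $c_1\le X$ with a prime factor in $\mathcal E$ is
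$$\ll U\sum_{\ell\in\mathcal E,\ z<\ell\le X}\frac1\ell=o(1).$$
We may therefore delete these $c$ from $\mathcal C$.

*Step 3: separated pairs.* Put $Z=\exp(\sqrt{\log X})$. Call $c,c'\in\mathcal C$ *separated* if every prime $\ell\mid c_1c_1'$ satisfies
$$\ell^2\nmid cc',\qquad(\ell-1,\varphi(cc'/\ell))\le Z .$$
Let $R=(\log X)^{40}$. A pair that is not separated has one of the following properties.

- The square of a prime $r>R$ divides $cc'$.
- A prime $r>R$ divides $\ell-1$ and $\ell'-1$, for two distinct primes $\ell,\ell'$ dividing $cc'$.
- An $R$-smooth number larger than $Z$ divides $\ell-1$, for a prime $\ell\mid cc'$.

At most $\tau(d)X^2/d$ pairs have $d\mid cc'$, and $\sum_{\ell\le X,\ \ell\equiv1\,(d)}1/\ell\ll(\log X)/d$. So the first two properties hold for $O(X^2(\log X)^2/R)$ pairs. By Rankin's trick, the third holds for $O(X^2Z^{-1/\log R}\log^2X)$ pairs.

Since $\sum_{c\le X}\tau(c)^4\ll X(\log X)^{15}$, Cauchy–Schwarz shows that the pairs that are not separated contribute $o(1)$ to $\big|\sum(F-G)w\Psi\big|^2$.

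*Step 4: the large primes.* For a separated pair, (2.1) gives
$$F(c)=G(c)\prod_{\ell\mid c_1}F\big(a\,\overline{(c/\ell)}^{\,2};\ell\big),$$
and likewise for $c'$. Let $\mathbb E$ be the mean over $m$ modulo $\varphi(cc')$ in case (i), and over the units $q$ modulo $cc'$ in case (ii). We claim that deleting the factor at one prime $\ell\mid c_1c_1'$ changes the mean of a product of these factors by a ratio $1+o(1)$.

In case (ii) this follows from the Chinese remainder theorem and $g_a(\ell)=1+O(1/\ell)$.

In case (i), all the other factors are nonnegative and have period dividing $N=\varphi(cc'/\ell)$. As $m$ runs through a class modulo $N$, the power $p^m$ runs through a coset of a subgroup of $\mathbb F_\ell^\times$ of order
$$\frac{o_\ell}{(o_\ell,N)}\ge\frac{\sqrt\ell\,\exp((\log z)^{2/3})}Z .$$
The claim follows from Lemma 3.3, because $Z=o(\exp((\log z)^{2/3}))$.

There are at most $2U$ such primes. So each of $\mathbb E\,F(c)F(c')$, $\mathbb E\,F(c)G(c')$ and $\mathbb E\,G(c)F(c')$ equals $(1+o(1))\,\mathbb E\,G(c)G(c')$.

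We now pass from $\mathbb E$ to the actual average. In case (i), the four products are nonnegative with period at most $X^2$, so the relative error is $O(X^2/M)$. In case (ii), let $E(d,x)$ be the error in the count of primes in $(Q,2Q]$ that are congruent to $x$ modulo $d$. The total error over all pairs is
$$\ll\frac{\log Q}{QX^2}\sum_{d\le X^2}\tau(d)^5\sideset{}{^*}\sum_{x\bmod d}|E(d,x)|=o(1).$$
This follows from Cauchy–Schwarz and the Barban–Davenport–Halberstam bound $\sum_{d\le Q^{2/3}}\sum_x^*E(d,x)^2\ll_A Q^2(\log Q)^{-A}$.

Therefore the average of $\big|\sum(F-G)w\Psi\big|^2$ is at most $o(1)$ times the average of $\big(\sum Gw\Psi\big)^2$, plus $o(1)$. By (3.3), this is $o(1)$. ∎

## 4. The Eichler–Selberg trace formula

Let $n=p^m$ with $\kappa=\sqrt n/K\ge1$, and put $\nu=k-1$. We work in setting (H). The Hurwitz class number of $4n-t^2$ is $\sqrt{4n-t^2}\,a_n(t)/\pi$, so the trace formula [Za] reads
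$$\sum_{f\in B_k}\lambda_f(n)=-\frac1\pi\sum_{t^2<4n}a_n(t)\sin\nu\omega_t+O(1).$$
Since $2\cos m\theta_f=\lambda_f(p^m)-\lambda_f(p^{m-2})$, we obtain
$$P_k(m)=-\frac1\pi\sum_{t^2<4n}A(t)\sin\nu\omega_t+O(1),\qquad A(t)=a_n(t)-\mathbf 1_{p\mid t}\,a_{n/p^2}(t/p).\tag{4.1}$$
By Lemma 2.1, $A$ is almost periodic with the real even coefficients $B(\xi)=\beta_n(\xi)-p^{-1}\beta_{n/p^2}(p\xi)$.

### 4.1 Proof of Theorem 1.1 (i) and (ii)

Since $A$ is even and $\nu$ is odd, the sum in (4.1) has the same modulus as $\sum A(t)e^{-i\nu\omega_t}$. Poisson summation gives
$$\sum_{\nu\text{ odd}}\Phi(\nu/K)e^{-i\nu x}=\frac K2\sum_j(-1)^j\hat\Phi(K(x+\pi j)).$$
For $x=\omega_t-\omega_{t'}$, the terms $j\ne0$ are negligible except for $O(1)$ pairs at opposite ends of $I$. Also $\sum_k\Phi(\nu/K)\,2d_k\sim K^2/12$. Provided that $\mathcal V$ is bounded, Proposition 2.3 with $V=1$ gives
$$\mathcal F(m,K)=\frac1\pi\int_0^\pi\frac{\mathcal V(4\pi\kappa\sin\theta)}{2\zeta(2)}\,d\theta+o(1).\tag{4.2}$$

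Let $p\nmid c$ and $(b,c)=1$. By Lemma 2.2, up to errors $O(1/n)$,
$$B\Big(\frac bc\Big)=\frac{S(b^2p^m,1;c)}{c^2}w(c)^{1/2},\qquad B\Big(\frac b{pc}\Big)=-\frac{S(b^2p^{m-2},1;c)}{(p-1)c^2}w(c)^{1/2}\quad(p\nmid b),$$
and $B$ vanishes at all other fractions. At a fraction with denominator $c$, the error is also $O(c^{-3/2+\epsilon})$. The contribution of the errors alone to $\mathcal V(H)$ is therefore
$$\ll H\sum_cc\min(n^{-2},c^{-3+\epsilon})\ll Hn^{-2/3+\epsilon}=o(1).$$
By Minkowski's inequality and Lemma 3.4,
$$\mathcal V(H)=\sum_b\frac{\mathcal M(b^2p^m;bH)}{b^2}+\frac{p^2}{(p-1)^2}\sum_{p\nmid b}\frac{\mathcal M(b^2p^{m-2};bH/p)}{b^2}+o(1)\ll1.\tag{4.3}$$
This proves (i).

By (3.1), replacing each $\mathcal M$ in (4.3) by $\mathfrak S(bp)$ gives
$$\Big(1-\frac1p\Big)\zeta(2)+\Big(1+\frac1p\Big)\zeta(2)=2\zeta(2).$$
Proposition 3.1(i) and dominated convergence in $b$ now show that, for fixed $s>0$,
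$$\frac1M\sum_{M<m\le2M}|\mathcal V(s\kappa)-2\zeta(2)|\to0\qquad(\kappa\to\infty,\ M\ge\kappa^3).\tag{4.4}$$
Dominated convergence in (4.2) proves (ii). ∎

### 4.2 Proof of Theorem 1.1 (iii)

First fix $\kappa$ and let $m\to\infty$. Put $\mathcal X=P_k(m)/\sqrt{2d_k}$, $u=\nu/K$ and $y_\xi=4\pi\kappa\xi$. Let $A_R$ be the part of the Fourier series of $A$ with denominators at most $R$. Apply the computation leading to (4.2) to $A-A_R$, and use (2.3). It shows that replacing $A$ by $A_R$ changes $\mathcal X$ by $O_\kappa(R^{-1/3})+o(1)$ in $L^2$.

Bessel's integral and the recurrence $J_{\nu-1}(x)+J_{\nu+1}(x)=2\nu J_\nu(x)/x$ give
$$\int_{-Y}^Y\sin(\nu\omega_t)\,e(t\xi)\,dt=-i^k\frac{\nu}{2\xi}J_\nu(Ky_\xi)\qquad(\xi>0).$$
The integral is even in $\xi$ and vanishes at $\xi=0$. By Poisson summation,
$$-\frac1\pi\sum_tA_R(t)\sin\nu\omega_t=\frac{i^k\nu}\pi\sum_{\xi=b/c>0,\ c\le R}\frac{B(\xi)}\xi J_\nu(Ky_\xi).$$
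Since $J_\nu(Ky)\ll(Ky)^{-1/2}$ for $y\ge4$, the terms with $y_\xi>\Xi$ contribute $O_{\kappa,R}(\Xi^{-1/2})$ to $\mathcal X$.

Finitely many terms remain, and $u$ stays away from their $y_\xi$ outside an event of arbitrarily small probability. Debye's asymptotics show that $J_\nu(Ky)$ is exponentially small for $y<u$. For $y>u$ they give
$$J_\nu(Ky)=\sqrt{\frac2{\pi K}}\,\frac{\cos(K\Theta_y(u)-\pi/4)+o(1)}{(y^2-u^2)^{1/4}},\qquad\Theta_y(u)=\sqrt{y^2-u^2}-u\arccos\frac uy .$$
The functions $\Theta_y''(u)=(y^2-u^2)^{-1/2}$ are analytic and linearly independent. By van der Corput's second derivative test and Weyl's criterion, the phases become uniform and independent of each other and of $u$, in each class of $k$ modulo $4$.

Let $\Xi\to\infty$ and then $R\to\infty$. We conclude that the law of $\mathcal X$ is within $o(1)$, in the Lévy metric, of the law of
$$\mathcal Z=\sqrt{\frac{12u}{\pi^3}}\sum_{y_\xi>u}\frac{B(\xi)}\xi\,\frac{\cos\vartheta_\xi}{(y_\xi^2-u^2)^{1/4}}.$$
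Here $u$ has density proportional to $\Phi$, and the $\vartheta_\xi$ are independent uniform angles. Given $u$, the variance of $\mathcal Z$ is
$$\frac{6u}{\pi^3}\int_{y>u}\frac{d\varrho(y)}{y^2\sqrt{y^2-u^2}},\qquad\varrho=(4\pi\kappa)^2\sum_{\xi>0}B(\xi)^2\delta_{y_\xi}.$$

We have $\int\Phi(y/s)\,d\varrho=s^2\mathcal V(4\pi\kappa/s)$, and (4.3) and (4.4) hold for every choice of $\Phi$. Hence $\varrho([s,2s])\ll s^2$ for $s\ge1$. Moreover, as $\kappa\to\infty$, the measure $\varrho$ tends vaguely to $2\zeta(2)\,y\,dy$ in mean over $m$. For this limit the variance is
$$\frac{2u}\pi\int_u^\infty\frac{dy}{y\sqrt{y^2-u^2}}=1 .$$

Fix a small $\delta>0$. On average over $u$, the terms with $y<u+\delta$ or $y>1/\delta$ contribute $O(\sqrt\delta)$ to the variance. The other terms have denominators $\gg\delta\kappa$, so each has $\varrho$-mass $O_\delta(\kappa^{-1/2})$ by Lemma 2.1. Lindeberg's theorem therefore applies to them, conditionally on $u$. Letting $\kappa\to\infty$ and then $\delta\to0$ proves (iii). ∎

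### 4.3 Proof of Corollary 1.2

We have $\int2\cos m\theta\,d\mu_p\ll p^{-m/2}$, and $2\cos m\theta$ has variation $4m$ on $[0,\pi]$. For $k\asymp p^{m/2}/\kappa$ it follows that
$$|P_k(m)|\le4m\,d_k\,D(\mu_k,\mu_p)+O(1).$$
So a weight violating the corollary has $P_k(m)=o(\sqrt{d_k})$.

Take $\Phi>0$ on $(1,2)$ and put $\kappa_j=(7/5)^j\kappa$. As $m$ varies and $j$ takes $O_p(1)$ values, the intervals $[\frac54K,\frac74K]$ with $K=p^{m/2}/\kappa_j$ cover all large weights. By Theorem 1.1(iii), the violating weights have upper logarithmic density $o(1)$ as $\kappa\to\infty$. ∎

## 5. The Selberg trace formula

### 5.1 The geometric side

Apply the trace formula for $(\Gamma_0(q),\chi)$ [He, BS] to the function $\phi(L(x-r))+\phi(L(x+r))$, where $r\asymp T$. The identity term gives $(q+1)r\hat\phi(0)/6L$, up to a negligible error. Exceptional eigenvalues and the elliptic, parabolic and continuous terms contribute $O(\log^2T)$. For the last of these we use that the scattering determinant is built from gamma factors and Dirichlet $L$-functions on the edge of the critical strip.

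We write the hyperbolic terms on $PSL_2(\mathbb Z)$, using the induced representation. Its character at a matrix $P$ of trace $t$ is
$$\psi_\chi(t)=\sum_{x+\bar x\equiv t\ (q)}\chi(x),$$
unless $P\equiv\pm I \pmod q$, in which case it is $q+1$. The classes of trace $t$ have total primitive length $2\sqrt{t^2-4}\,a_1(t)$ [SY]. Those with $P\equiv\pm I$ correspond to the quadratic forms divisible by $q$. In setting (L), with $V(\omega)=\hat\phi(2\omega/L)$, we get
$$N_\chi(r)-\frac{(q+1)r\hat\phi(0)}{6L}=\frac2{\pi L}\sum_{t\ge3}\big(a_1(t)\psi_\chi(t)+E(t)\big)V(\omega_t)\cos2r\omega_t+O(\log^2T).\tag{5.1}$$
Here $E(t)=\mathcal L(1,(t^2-4)/q^2)$ if $q^2\mid t^2-4$, and $E(t)=0$ otherwise.

The support of $V$ forces $t\ll qT\,Q^{0.26}$. Only pairs with $|t-t'|\ll q^{1.3}$ correlate, so the terms $E(t)$ have mean square $O(T^{1+\epsilon}q^{-1/2})$, which is negligible.

Take $K=2T$ and $Y=K^{26/25}$. The function $\psi_\chi$ is real, bounded by $2$, and $q$-periodic. Its Fourier coefficients are
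$$\tilde\psi_\chi(y)=\frac1q\sum_x\chi(x)\,e\Big(-\frac{y(x+\bar x)}q\Big).$$
By Lemma 2.1 and Parseval's identity, $A=a_1\psi_\chi$ is almost periodic with coefficients
$$B(\xi)=\sum_{y\bmod q}\tilde\psi_\chi(y)\,\beta_1(\xi-y/q).$$
Square (5.1) and integrate over $r$. The terms involving $\omega_t+\omega_{t'}$ are negligible. Writing $\mathbb E_\chi$ for the mean over even $\chi$, Proposition 2.3 shows that the main part of $\Sigma^2(q,T)$ is
$$\frac{2T}{\pi^3L^2}\int\hat\phi(2\omega/L)^2\ \mathbb E_\chi\mathcal V(qx)\,d\omega+O(T^{199/200}),\qquad x=\frac{2\pi\sinh\omega}{qT}\ll Q^{0.26}.\tag{5.2}$$

### 5.2 Proof of Theorem 1.3

The values of $\beta_1$ at denominators divisible by $q$ have squares summing to $O(q^{-2+\epsilon})$. By Parseval's identity and (2.3), their part of $B$ alone contributes $O(q^{0.6})$ to $\mathcal V(qx)$.

The rest of $B$ is supported on the fractions $b/(qc)$ with $(c,bq)=1$, where it equals $\beta_1(b\bar q/c)\,\tilde\psi_\chi(b\bar c)$. By orthogonality,
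$$\mathbb E_\chi|\tilde\psi_\chi(y)|^2=\frac{q-1+S(2y,2y;q)}{q^2}.$$
This is $q^{-1}(1+O(q^{-1/2}))$ for $q\nmid y$, and it is $O(1/q)$ for all $y$. Lemmas 2.2 and 3.4 and Minkowski's inequality give
$$\frac1q\,\mathbb E_\chi\mathcal V(qx)=\sum_b\frac{\mathcal M(b^2/q^2;bx)}{b^2}+O(q^{-1/10}).\tag{5.3}$$

Since $\mathcal M(a;X)=0$ for $X<1$, the series in (5.3) is $O(\min(1,x))$. For $x\to\infty$ with $x\ll Q^{0.26}$, it tends to $\zeta(2)$ in mean over $q$, by Proposition 3.1(ii) and (3.1).

We have $d\omega\le dx/x$, and $x=1$ corresponds to $\omega=L+O(1)$. So the integral in (5.2) equals
$$q\,\zeta(2)\int_L^\infty\hat\phi(2\omega/L)^2\,d\omega,$$
with an error whose mean absolute value over $q$ is $o(QL)$. By Markov's inequality, all but $o(Q/\log Q)$ primes satisfy
$$\Sigma^2(q,T)=\frac{2T}{\pi^3L^2}\cdot\frac{\pi^2q}6\cdot\frac L2\Big(\int_2^\infty\hat\phi^2+o(1)\Big)=\frac{qT}{12\pi L}\Big(\int_{|u|>2}\hat\phi^2+o(1)\Big).\qquad∎$$
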